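\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}

\begin{document}

\title[Noetherian connected Hopf algebras]
{Growth and the Gorenstein property for \\ noetherian connected Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brown and Goodearl asked whether every noetherian Hopf algebra is
Gorenstein. We show that the answer is yes for all connected graded Hopf
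algebras over fields of positive characteristic, with no hypothesis on
growth, commutativity or cocommutativity. A noetherian Hopf algebra of this
kind has finite Gelfand-Kirillov dimension, and is Auslander-Gorenstein,
Cohen-Macaulay and Artin-Schelter Gorenstein. In characteristic 0 we treat
the larger class of connected Hopf algebras whose augmentation ideal is
residually nilpotent. When such an algebra is noetherian, we prove that all
of these properties follow from finite injective dimension, and that they
hold exactly when the space of primitive elements is finite dimensional.
This reduces the question, for that class, to a case of the Sierra-Walton
conjecture on enveloping algebras. Applications to rigid dualising complexes
and to loop space homology are given.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}
\label{sec0}

\subsection{}
\label{sec0.1}
Brown and Zhang \cite{BZ} showed that a noetherian Hopf algebra $A$ with
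bijective antipode has a rigid dualising complex and a Nakayama automorphism,
provided that $A$ is \emph{Artin-Schelter} (AS-)\emph{Gorenstein}. Whether
this proviso can be deleted is a question going back to \cite{BG}. Its current
form \cite[Question 1.1]{Br} is as follows.

\begin{question}
Is every noetherian Hopf algebra Auslander-Gorenstein and AS-Gorenstein?
\end{question}

The positive answers listed in \cite[Theorem 3.3]{Br} start from extra
information about $A$: a polynomial identity, finite growth, a supply of
normal elements, or an explicit presentation. Our aim is to extract such
information from the ascending chain condition itself. We do this for Hopf
algebras which are \emph{connected}, meaning that the coradical is the base
field $k$, and which are graded or close to being so. We do not settle the
question in general.

\subsection{Positive characteristic}
\label{sec0.2}
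A \emph{connected graded Hopf algebra} is a Hopf algebra
$A=\bigoplus_{n\geq 0}A_n$ with $A_0=k$ whose product and coproduct preserve
degree. Write $A^+$ for the augmentation ideal. Our main result is proved in
(\ref{sec4.3}).

\begin{theorem}
Let $A$ be a noetherian connected graded Hopf algebra over a field of
characteristic $p>0$.
\begin{enumerate}
\item[(a)]
$A^+$ is generated by a finite sequence of homogeneous elements, each of which
is central and primitive modulo its predecessors.
\item[(b)]
$d:=\GKdim A$ is finite.
\item[(c)]
$A$ is Auslander-Gorenstein, Cohen-Macaulay and AS-Gorenstein, of injective
dimension $d$.
\end{enumerate}
\end{theorem}

Stephenson and Zhang \cite{StZ} proved that noetherian connected graded
algebras have subexponential growth, which leaves the well-known problem of
whether the growth must be polynomial. Part (b) solves this problem for graded
Hopf algebras in positive characteristic. For algebras generated in degree
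one, the coproduct need not respect the grading; see (\ref{sec6.2}).

\subsection{Characteristic zero}
\label{sec0.3}
Here we can dispense with the grading, but the conclusion is an equivalence.
Call $A$ \emph{residually nilpotent} if $\bigcap_m (A^+)^m=0$, and let $P(A)$
be its Lie algebra of primitive elements. The following is proved in
(\ref{sec5.4}).

\begin{theorem}
Let $A$ be a noetherian, connected, residually nilpotent Hopf algebra over an
algebraically closed field of characteristic 0. The following are equivalent.
\begin{enumerate}
\item[(a)] $A$ has finite injective dimension.
\item[(b)] $\dim_k P(A)<\infty$.
\item[(c)] $\GKdim A<\infty$.
\item[(d)] $A$ is Auslander regular, Cohen-Macaulay and AS-regular.
\end{enumerate}
\end{theorem}

The new implications are (a)$\Rightarrow$(b)$\Rightarrow$(c), while
(c)$\Rightarrow$(d) is due to Zhuang \cite{Zh}. It is not known whether
noetherian connected Hopf algebras in characteristic 0 have finite
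GK-dimension \cite[\S3.2]{Br}. Sierra and Walton \cite{SW} conjectured that
$U(\g)$ is noetherian only if $\dim_k\g<\infty$. The theorem shows that, in
the residually nilpotent case, enveloping algebras are the only obstacle.

\begin{corollary}
Over an algebraically closed field of characteristic 0, Question \ref{sec0.1}
has a positive answer for all connected residually nilpotent Hopf algebras if
and only if the Sierra-Walton conjecture holds for all residually nilpotent
Lie algebras.
\end{corollary}

\subsection{Dualising complexes}
\label{sec0.4}
Theorem \ref{sec0.2} makes the results of \cite{BZ} unconditional for the
algebras which it covers. Let $S$ denote the antipode.

\begin{corollary}
Let $A$ and $d$ be as in Theorem \ref{sec0.2}, with $k$ algebraically closed.
Then $A$ has rigid dualising complex ${}^{S^2}\!A^1[d]$, its Nakayama
automorphism is $S^2$, and $S^4$ is inner. If $A$ has finite global dimension,
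then its twisted Hochschild homological and cohomological dimensions are both
$d$.
\end{corollary}

\subsection{Earlier work}
\label{sec0.5}
Question \ref{sec0.1} was answered for affine noetherian PI Hopf algebras by
Wu and Zhang \cite{WZ}, and the affine hypothesis was removed in \cite{HTWZ}.
Lu, Wu and Zhang \cite{LWZ} dealt with filtered Hopf algebras having enough
normal elements, and we use their theorem. Connected and connected graded Hopf
algebras in characteristic 0 were treated in \cite{Zh} and \cite{BGZ},
assuming finite GK-dimension.

Closest to Theorem \ref{sec0.2} is the work of F\'elix, Halperin and Thomas
\cite{FHT}. They show that a noetherian \emph{cocommutative} graded Hopf
algebra has polynomial growth, assuming that it has \emph{finite depth}, that
is, that $\Ext^*_A(k,A)\neq0$. Finite depth is itself part of what Question
\ref{sec0.1} asks for. We remove both hypotheses in positive characteristic,
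also under the sign convention used in topology (\ref{sec6.3}). For enveloping
algebras, Summerfield and Topley \cite{ST} have recently proved the
Sierra-Walton conjecture in positive characteristic for graded Lie algebras
satisfying conditions on growth. For characteristic 0 see \cite{SW} and
\cite{Ma}.

\subsection{}
\label{sec0.6}
Background on algebras and on Hopf algebras is collected in \S\S1 and 2. In
\S3 we use the acyclicity of the Weil algebra to bound spaces of invariant
polynomials, and compare the bound with the invariants supplied by $p$th
powers. In \S4 this is used to produce central primitive elements, and Theorem
\ref{sec0.2} follows. Theorem \ref{sec0.3} is proved in \S5, by an independent
argument. The applications are in \S6.

\section{General preparations}
\label{sec1}

\subsection{Notation}
\label{sec1.1}
The field $k$ is arbitrary unless we say otherwise, and $\otimes$ means
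$\otimes_k$. Modules are left modules, and noetherian means left and right
noetherian. An algebra is \emph{affine} if it is finitely generated. If $V$ is
a graded vector space with finite dimensional components, $V^*$ denotes its
graded dual. For Hopf algebras we follow \cite{Mo}, writing
$\Delta(a)=\sum a_1\otimes a_2$ for the coproduct and $\epsilon$ for the
counit. No signs are used in tensor products of algebras, except in
(\ref{sec6.3}).

\subsection{Homological conditions}
\label{sec1.2}
Let $A$ be a noetherian Hopf algebra. The \emph{grade} of a module $M$ is
$j(M)=\inf\{i\mid \Ext^i_A(M,A)\neq0\}$.

\begin{definition}
Suppose that $A$ has finite injective dimension $d$ on both sides. Each of the
following conditions is to hold on both sides.
\begin{enumerate}
\item[(a)]
$A$ is \emph{AS-Gorenstein} if $\Ext^i_A(k,A)$ vanishes for $i\neq d$ and is
one-dimensional for $i=d$.
\item[(b)]
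$A$ is \emph{Auslander-Gorenstein} if $j(N)\geq i$ whenever $M$ is finitely
generated and $N$ is a submodule of $\Ext^i_A(M,A)$.
\item[(c)]
$A$ is \emph{Cohen-Macaulay} if $j(M)+\GKdim M=\GKdim A<\infty$ for all
finitely generated $M\neq0$.
\end{enumerate}
In (a) and (b), ``Gorenstein'' is replaced by ``regular'' when $A$ has finite
global dimension.
\end{definition}

If (a) and (c) both hold, then $d=j(k)=\GKdim A$. We need two known criteria
for these conditions. The first is the graded case of
\cite[Theorem 0.4]{LWZ}, and the second is \cite[Corollary 6.10]{Zh} together
with \cite[Lemma 6.1]{BZ}. See also \cite[Theorem 3.3(v),(vii)]{Br}.

\begin{proposition}
\begin{enumerate}
\item[(a)]
Let $A$ be a noetherian Hopf algebra which is connected graded as an algebra.
Suppose that each graded prime factor of $A$ other than $k$ contains a
non-zero homogeneous normal element of positive degree. Then $A$ is
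Auslander-Gorenstein, Cohen-Macaulay and AS-Gorenstein.
\item[(b)]
A connected Hopf algebra of finite GK-dimension over an algebraically closed
field of characteristic 0 is Auslander regular, Cohen-Macaulay and AS-regular.
\end{enumerate}
\end{proposition}

\subsection{Graded algebras}
\label{sec1.3}

\begin{lemma}
Let $B$ be a connected graded algebra.
\begin{enumerate}
\item[(a)]
A graded module $M$ which is bounded below is finitely generated if and only
if $\dim_k\Tor_0^B(k,M)<\infty$.
\item[(b)]
If $B$ is noetherian and $M$ is finitely generated and graded, then each
$\Tor_i^B(k,M)$ is finite dimensional. In particular, $B$ is affine and
finitely presented.
\item[(c)]
If $B$ is affine and $B/I$ is finitely presented, then $I$ is finitely
generated as an ideal.
\item[(d)]
Let $z$ be a homogeneous normal element of positive degree. If $B/zB$ is
noetherian, so is $B$. If the Hilbert function of $B/zB$ is polynomially
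bounded, so is that of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the graded Nakayama lemma. For (b), resolve $M$ by finitely
generated free modules, and recall that $\Tor_1^B(k,k)$ and $\Tor_2^B(k,k)$
count minimal generators and relations. Part (c) holds because finite
presentability does not depend on the choice of a finite generating set. The
first claim of (d) is \cite[Lemma 8.2]{ATV}, and the second follows from
$\dim B_n\leq\dim(B/zB)_n+\dim B_{n-\deg z}$.
\end{proof}

\section{Hopf algebra preparations}
\label{sec2}

\subsection{Hopf subalgebras}
\label{sec2.1}
Let $A$ be a connected Hopf algebra; this includes the connected graded case.
The antipode of $A$ is bijective, and every sub-bialgebra is a Hopf
subalgebra. Moreover $A$ is free on both sides over each Hopf subalgebra $K$
\cite{Ra}. Thus $AI\cap K=I$ for every left ideal $I$ of $K$, and similarly on
the right. This gives the

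\begin{lemma}
Every Hopf subalgebra of a noetherian connected Hopf algebra is noetherian.
\end{lemma}

Let $K$ be the subalgebra generated by $P(A)$. In characteristic 0 we have
$K=U(P(A))$ \cite[Theorem 5.6.5]{Mo}. If $A$ is graded and $k$ has
characteristic $p>0$, then $P(A)$ is a graded restricted Lie algebra, and $K$
is its restricted enveloping algebra $u(P(A))$. Conversely $P(u(L))=L$ for
every positively graded restricted Lie algebra $L$
\cite[Theorem 6.11]{MM}.

\subsection{Central primitive elements}
\label{sec2.2}
Part (b) of the next lemma is a standard device for finite dimensional graded
Hopf algebras; compare \cite{Wi}.

\begin{lemma}
Let $A\neq k$ be a connected graded Hopf algebra.
\begin{enumerate}
\item[(a)]
If $z\in P(A)$ commutes with $A_i$ for all $i<n$, then $[z,A_n]\subseteq P(A)$.
\item[(b)]
If $\dim_kP(A)<\infty$, then $A$ has a non-zero homogeneous central primitive
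element.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $n\geq1$. For $b\in A_n$, the element
$\Delta(b)-b\otimes1-1\otimes b$ lies in $\sum_{0<i<n}A_i\otimes A_{n-i}$, so
it commutes with $\Delta(z)=z\otimes1+1\otimes z$. Hence
$\Delta[z,b]=[z,b]\otimes1+1\otimes[z,b]$.

(b) The first non-zero component of $A^+$ consists of primitive elements, so
$P(A)\neq0$. Take $0\neq z\in P(A)$ homogeneous of the largest possible
degree. Suppose that $n\geq1$ and that $z$ commutes with $A_i$ for $i<n$. By
(a), $[z,A_n]$ consists of primitive elements of degree greater than $\deg z$,
so it is zero. By induction $z$ is central.
\end{proof}

\subsection{Polycentral Hopf algebras}
\label{sec2.3}
An ideal generated by primitive elements is a Hopf ideal, so the following
definition makes sense.

\begin{definition}
A connected graded Hopf algebra $A$ is \emph{polycentral} if there are
homogeneous generators $z_1,\ldots,z_t$ of the ideal $A^+$ such that each
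$z_i$ is central and primitive in $A/(z_1,\ldots,z_{i-1})$.
\end{definition}

\begin{proposition}
Let $A$ be polycentral. Then $A$ is noetherian, has finite GK-dimension, and
is Auslander-Gorenstein, Cohen-Macaulay and AS-Gorenstein.
\end{proposition}

\begin{proof}
Applying Lemma \ref{sec1.3}(d) $t$ times shows that $A$ is noetherian, with
polynomially bounded Hilbert function. So $\GKdim A<\infty$. If $Q\neq A^+$ is
a graded prime ideal, the first $z_i$ not in $Q$ has a non-zero central image
in $A/Q$. Now apply Proposition \ref{sec1.2}(a).
\end{proof}

\section{The Weil algebra}
\label{sec3}

Throughout this section $\g=\bigoplus_{n\geq1}\g_n$ is a graded Lie algebra
with finite dimensional components. We call this grading the \emph{weight}, to
distinguish it from cohomological degree.

\subsection{Definition}
\label{sec3.1}
The construction is the classical one of \cite{Ca}. We spell it out because it
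is needed in infinite dimensions and in all characteristics. Choose an ordered
homogeneous basis $\{e_a\}$ of $\g$, and write $[e_b,e_c]=\sum_ac^a_{bc}e_a$.
Put
$$W\;=\;S(\g^*)\otimes\Lambda(\g^*),\qquad
W^{j,i}\;=\;S^j(\g^*)\otimes\Lambda^i(\g^*),$$
and give $W^{j,i}$ degree $2j+i$. Let $\phi^a\in W^{1,0}$ and
$\theta^a\in W^{0,1}$ be the elements dual to $e_a$, both with the weight of
$e_a$. Then $W$ is finite dimensional in each weight. Define odd derivations
$\delta$ and $\kappa$ of $W$ by
\begin{align*}
\delta\theta^a&=-\sum_{b<c}c^a_{bc}\,\theta^b\theta^c, &
\delta\phi^a&=-\sum_{b,c}c^a_{bc}\,\theta^b\phi^c,\\
\kappa\theta^a&=\phi^a, & \kappa\phi^a&=0.
\end{align*}
The sums are finite, and both maps preserve weight and raise degree by one.
Here $\delta$ is the Chevalley-Eilenberg differential with coefficients in
$S(\g^*)$, and $\kappa$ is the Koszul differential, so $\delta^2=\kappa^2=0$.

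\begin{lemma}
The map $D=\delta+\kappa$ is a differential, and $(W,D)$ is acyclic in every
positive weight.
\end{lemma}

\begin{proof}
Since $c^a_{bb}=0$ and $c^a_{bc}=-c^a_{cb}$,
$$\kappa\delta\theta^a=\sum_{b,c}c^a_{bc}\,\theta^b\phi^c=-\delta\kappa\theta^a,
\qquad
\kappa\delta\phi^a=-\sum_{b,c}c^a_{bc}\,\phi^b\phi^c=0=\delta\kappa\phi^a.$$
Thus the derivation $\delta\kappa+\kappa\delta$ is zero, and $D^2=0$. Now
$\kappa$ preserves $i+j$, whereas $\delta$ increases it. Filtering by $i+j$,
which is bounded in each weight, we see that it suffices to treat
$(W,\kappa)$. This is the Koszul complex of the variables $\phi^a$ in the
polynomial ring $S(\g^*)$. Over any field it is acyclic in positive weights.
\end{proof}

\subsection{A bound for invariant polynomials}
\label{sec3.2}
Let $U=U(\g)$, and let $\Gamma^j=S^j(\g^*)^*$ be the $j$th divided power of
the adjoint module. It is a non-negatively graded $U$-module with finite
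dimensional components, and $\Gamma^0=k$. The complex $(W^{j,\bullet},\delta)$
is the graded dual of the Chevalley-Eilenberg chain complex with coefficients
in $\Gamma^j$. Hence
\begin{equation}
\label{E1}
H^i(W^{j,\bullet},\delta)\;\cong\;\Tor^U_i(k,\Gamma^j)^*.
\end{equation}
For $i=0$ this is the space $S^j(\g^*)^{\g}$ of invariant polynomials.

\begin{proposition}
For every $j\geq1$,
$$\dim_k\Tor_0^U(k,\Gamma^j)\;=\;\dim_kS^j(\g^*)^{\g}\;\leq\;
\sum_{r=1}^{j}\dim_k\Tor^U_{2r-1}(k,\Gamma^{j-r}).$$
\end{proposition}

\begin{proof}
Fix a positive weight, and filter the corresponding finite dimensional
subcomplex of $(W,D)$ by the symmetric degree $j$. This is preserved by
$\delta$ and increased by $\kappa$. So the spectral sequence has
$$E_1^{j,i}=H^i(W^{j,\bullet},\delta),\qquad
d_r:E_r^{j,i}\longrightarrow E_r^{j+r,\;i-2r+1},$$
and it converges to zero by Lemma \ref{sec3.1}. All differentials leaving
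$E_r^{j,0}$ vanish, as their targets have negative exterior degree. Those
arriving at $E_r^{j,0}$ come from $E_r^{j-r,2r-1}$, with $1\leq r\leq j$.
Since nothing survives,
$$\dim E_1^{j,0}\;\leq\;\sum_{r=1}^j\dim E_1^{j-r,2r-1}.$$
Sum over the weights and use (\ref{E1}).
\end{proof}

\subsection{The noetherian case}
\label{sec3.3}

\begin{proposition}
Suppose that $U(\g)$ is noetherian.
\begin{enumerate}
\item[(a)]
For all $j\geq0$, the module $\Gamma^j$ is finitely generated and
$S^j(\g^*)^{\g}$ is finite dimensional.
\item[(b)]
If $k$ has characteristic $p>0$, then $\g$ is finite dimensional.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The case $j=0$ is clear. If $\Gamma^0,\ldots,\Gamma^{j-1}$ are finitely
generated, then the upper bound in Proposition \ref{sec3.2} is finite, by
Lemma \ref{sec1.3}(b). So $\Gamma^j$ is finitely generated, by Lemma
\ref{sec1.3}(a).

(b) The Lie algebra $\g$ acts on $S(\g^*)$ by derivations, so it annihilates
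all $p$th powers. The elements $(\phi^a)^p$ are therefore linearly independent
members of $S^p(\g^*)^{\g}$. By (a), there are only finitely many of them.
\end{proof}

\section{Positive characteristic}
\label{sec4}

In this section $k$ has characteristic $p>0$, and $A$ is a noetherian
connected graded Hopf algebra.

\subsection{The primitive elements}
\label{sec4.1}
The algebra $u(P(A))$ is noetherian, but $U(P(A))$ need not be, as
$A=k[x]$ shows. We therefore apply \S3 to a smaller Lie algebra.

\begin{proposition}
There is a finite dimensional graded Lie subalgebra $\g$ of $P(A)$, with
homogeneous basis $x_1,\ldots,x_m$, such that $P(A)$ is spanned by the
elements $x_a^{p^i}$, for $1\leq a\leq m$ and $i\geq0$.
\end{proposition}

\begin{proof}
Put $L=P(A)$ and $K=u(L)\subseteq A$. By Lemmas \ref{sec2.1} and
\ref{sec1.3}(b), $K$ is noetherian and finitely presented. Choose finitely
many homogeneous elements of $L$ which generate the algebra $K$. Let $\g$ be
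the ordinary Lie subalgebra of $L$ which they generate, and let $\{x_a\}$ be a
homogeneous basis of $\g$. The inclusion of $\g$ in $K$ extends to a graded
surjection
$$\pi:U(\g)\longrightarrow K,$$
whose kernel we call $I$.

By the Poincar\'e-Birkhoff-Witt (PBW) theorem, the elements $x_a^{p^i}$ of
$U(\g)$ form a basis of the restricted Lie algebra $\hat\g=P(U(\g))$, and
$U(\g)=u(\hat\g)$. Since $\ad(x^{p^i})=(\ad x)^{p^i}$, we have
$[\hat\g,\g]\subseteq\g$. Let $Z=\hat\g\cap I$, a graded restricted ideal of
$\hat\g$. Then
$$[Z,\g]\;\subseteq\;\g\cap I\;=\;0,$$
so $Z$ is central in $U(\g)$. The map $\pi$ embeds $\hat\g/Z$ in $L$. By the
restricted PBW theorem, the induced surjection
$$U(\g)/ZU(\g)\;=\;u(\hat\g/Z)\longrightarrow u(L)$$
is injective. Thus $I=ZU(\g)$ and $\pi(\hat\g)=L$.

As $U(\g)$ is affine and $K$ is finitely presented, $I$ is a finitely
generated ideal, by Lemma \ref{sec1.3}(c). It is therefore generated by
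finitely many homogeneous elements of $Z$. These are central of positive
degree, and $U(\g)/I=K$ is noetherian. Repeated use of Lemma \ref{sec1.3}(d)
shows that $U(\g)$ is noetherian. So $\g$ is finite dimensional by Proposition
\ref{sec3.3}(b), and the equality $\pi(\hat\g)=L$ is the spanning statement.
\end{proof}

\subsection{Passing to the centre}
\label{sec4.2}

\begin{lemma}
If $z\in P(A)$ commutes with $P(A)$, then $z^q$ is central in $A$ for some
power $q$ of $p$.
\end{lemma}

\begin{proof}
We show by induction on $n$ that some $z^q$ commutes with
$A_0,\ldots,A_n$. This suffices because $A$ is affine. The case $n=0$ is
trivial. Suppose that $w=z^q$ commutes with $A_i$ for $i<n$, and let
$b\in A_n$. Since $w$ is primitive, so is $[w,b]$, by Lemma \ref{sec2.2}(a).
Hence $[w,[w,b]]=0$, and
$$[w^p,b]\;=\;(\ad w)^p(b)\;=\;0.\qedhere$$
\end{proof}

\begin{proposition}
If $A\neq k$, then $A$ has a non-zero homogeneous central primitive element.
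\end{proposition}

\begin{proof}
Take $\g$ and $x_1,\ldots,x_m$ as in Proposition \ref{sec4.1}. If every $x_a$
is nilpotent, then $P(A)$ is finite dimensional and Lemma \ref{sec2.2}(b)
applies.

Otherwise, let $x$ be one of the $x_a$ which is not nilpotent. The map
$\ad x$ raises degrees, so it is nilpotent on the finite dimensional space
$\g$. For large $i$, therefore, $z=x^{p^i}$ commutes with $\g$, and hence with
$P(A)$. By the lemma some $z^q$ is central, and this element is non-zero,
homogeneous and primitive.
\end{proof}

\subsection{Proof of Theorem \ref{sec0.2}}
\label{sec4.3}
Suppose that homogeneous elements $z_1,\ldots,z_{i-1}$ of $A^+$ have been
chosen, each central and primitive modulo its predecessors. Then
$A/(z_1,\ldots,z_{i-1})$ is a noetherian connected graded Hopf algebra. If it
is not $k$, Proposition \ref{sec4.2} supplies a further element $z_i$, lying
outside $(z_1,\ldots,z_{i-1})$. The ascending chain condition forces this
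process to stop, so $A$ is polycentral. This is (a). Parts (b) and (c) follow
from Proposition \ref{sec2.3} and the equality $d=j(k)=\GKdim A$ noted in
(\ref{sec1.2}). \qed

\section{Characteristic zero}
\label{sec5}

In this section $k$ has characteristic 0, and Hopf algebras are connected but
not necessarily graded. The coradical filtration of a Hopf algebra $K$ is
written $k=K^{(0)}\subseteq K^{(1)}\subseteq\cdots$. It is a filtration by
Hopf algebra structure: $K^{(i)}K^{(j)}\subseteq K^{(i+j)}$ and
$\Delta(K^{(n)})\subseteq\sum_iK^{(i)}\otimes K^{(n-i)}$. If $K$ is a Hopf
subalgebra of $A$, then $K^{(n)}=K\cap A^{(n)}$. See \cite[Chapter 5]{Mo}.

\subsection{Small Hopf subalgebras}
\label{sec5.1}
Suppose that $\dim_kP(A)<\infty$, and let $K$ be a Hopf subalgebra of $A$. The
iterated coproduct embeds $K^{(n)}/K^{(n-1)}$ in $P(K)^{\otimes n}$. So each
$K^{(n)}$ is finite dimensional, and the graded Hopf algebra $(\gr K)^*$ is
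generated in degree one. Its elements of degree one are primitive, whence
$$(\gr K)^*\;=\;U(\mathfrak l_K)$$
for a finitely generated graded Lie algebra $\mathfrak l_K$. This is the
\emph{lantern} of \cite{WZZ}.

Call $K$ \emph{small} if $\dim_kK^{(n)}$ is bounded by a polynomial in $n$. By
the PBW theorem, this happens exactly when $\mathfrak l_K$ is finite
dimensional. A small Hopf algebra has finite GK-dimension, since
$V\subseteq K^{(r)}$ implies $V^n\subseteq K^{(rn)}$.

The next argument is modelled on the familiar use of finite presentability to
show that finitely generated hypercentral groups are nilpotent.

\begin{lemma}
If $\dim_kP(A)<\infty$ and $A$ is not small, then $A$ has a Hopf subalgebra
which is minimal subject to not being small.
\end{lemma}

\begin{proof}
Let $\{K_\alpha\}$ be a chain of Hopf subalgebras which are not small, and put
$K=\bigcap_\alpha K_\alpha$. By Zorn's lemma it is enough to show that $K$ is
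not small.

Let $B=(\gr A)^*$, an affine algebra. Write $(\gr K_\alpha)^*=B/I_\alpha$ and
$(\gr K)^*=B/I$. For each $n$, the finite dimensional space $K^{(n)}$ equals
$K_\alpha^{(n)}$ for some $\alpha$. Hence $I=\bigcup_\alpha I_\alpha$.

Suppose that $K$ is small. Then $B/I$ is the enveloping algebra of a finite
dimensional Lie algebra, so it is finitely presented. By Lemma
\ref{sec1.3}(c), $I$ is finitely generated, and thus $I=I_\alpha$ for some
$\alpha$. But then $\gr K_\alpha=\gr K$, so $K_\alpha$ is small, a
contradiction.
\end{proof}

\subsection{Finitely many primitives}
\label{sec5.2}

\begin{lemma}
Let $K\neq k$ be a connected, residually nilpotent Hopf algebra with
$\dim_kK^+/(K^+)^2<\infty$. There are a derivation $\partial$ of $K$ and a
proper Hopf subalgebra $K'$ such that
$$\ker\partial=K'\qquad\text{and}\qquad
\partial(K^{(m)})\subseteq K^{(m-1)}\quad\text{for all }m\geq1.$$
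\end{lemma}

\begin{proof}
Write $J=K^+$. Choose $n$ minimal such that $K^{(n)}+J^2=K$. Residual
nilpotence gives $J\neq J^2$, so $n\geq1$. Let $f$ be a non-zero linear form
on $K$ which vanishes on $K^{(n-1)}+J^2$. Since $f$ kills $k+J^2$, it
satisfies $f(ab)=f(a)\epsilon(b)+\epsilon(a)f(b)$. Hence
$$\partial(a)=\sum a_1f(a_2)\qquad\text{and}\qquad
\partial'(a)=\sum f(a_1)a_2$$
define derivations of $K$.

We claim that $\partial=\partial'$. If $a\in K^{(n)}$, then
$$\Delta(a)-a\otimes1-1\otimes a\;\in\;K^{(n-1)}\otimes K^{(n-1)}$$
by \cite[Lemma 5.3.2]{Mo}, and so $\partial(a)=f(a)1=\partial'(a)$. Thus the
derivation $\partial-\partial'$ vanishes on the subalgebra $C$ generated by
$K^{(n)}$. From $K^{(n)}+J^2=K$ we get $C+J^m=K$ for every $m$. Also
$\epsilon(\partial-\partial')=f-f=0$, so $\partial-\partial'$ maps $K$ into
$J$, and therefore preserves each $J^m$. It follows that
$$(\partial-\partial')(K)\;\subseteq\;\bigcap_mJ^m\;=\;0,$$
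which proves the claim.

By coassociativity and the claim,
$$\Delta\partial\;=\;(\mathrm{id}\otimes\partial)\Delta\;=\;
(\partial\otimes\mathrm{id})\Delta.$$
So the subalgebra $K'=\ker\partial$ is also a subcoalgebra, and is thus a Hopf
subalgebra. It is proper, because $\epsilon\partial=f\neq0$. Finally
$\partial$ lowers the coradical filtration, because $f(K^{(0)})=0$.
\end{proof}

\begin{proposition}
Let $A$ be a noetherian, connected, residually nilpotent Hopf algebra. If
$\dim_kP(A)<\infty$, then $\GKdim A<\infty$.
\end{proposition}

\begin{proof}
We show that $A$ is small. If not, let $K$ be a minimal Hopf subalgebra as in
Lemma \ref{sec5.1}. It is residually nilpotent. It is also noetherian, by
Lemma \ref{sec2.1}, so $K^+/(K^+)^2$ is finite dimensional. The lemma above
provides $K'$ and $\partial$, and $K'$ is small by minimality. Restricting
$\partial$ to $K^{(m)}$ gives
$$\dim_kK^{(m)}\;\leq\;\dim_kK'^{(m)}+\dim_kK^{(m-1)}$$
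for all $m\geq1$. Summing these inequalities shows that $K$ is small, a
contradiction.
\end{proof}

\subsection{The grade of the trivial module}
\label{sec5.3}
It remains to bound $P(A)$ by the injective dimension. The next lemma is a Lie
algebra counterpart of the inductive step for polycyclic groups in
\cite[Theorem 6.7]{BZ}.

\begin{lemma}
Let $\n$ be an ideal of codimension one in a Lie algebra $\g$, with $U(\n)$
noetherian. If $H^i(\g,U(\g))\neq0$, then $i\geq1$ and
$H^{i-1}(\n,U(\n))\neq0$.
\end{lemma}

\begin{proof}
Write $\g=\n\oplus kx$ and $U=U(\g)$. As a left $U(\n)$-module,
$U=\bigoplus_{m\geq0}U(\n)x^m$. The trivial $U(\n)$-module has a resolution by
finitely generated free modules, so
\begin{equation}
\label{E2}
H^l(\n,U)\;=\;\bigoplus_{m\geq0}H^l(\n,U(\n))\,x^m
\end{equation}
for all $l$. The Hochschild-Serre spectral sequence \cite{HS} reduces to the
exact sequence
$$H^{i-1}(\n,U)\longrightarrow H^i(\g,U)\longrightarrow H^i(\n,U)
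\stackrel{x}{\longrightarrow}H^i(\n,U).$$
If $c$ is a cocycle on $\n$ with values in $U(\n)$, then
$x\cdot(c\,x^m)=c\,x^{m+1}+c'x^m$, where
$$c'(y_1,\ldots,y_i)\;=\;[x,c(y_1,\ldots,y_i)]-
\sum_lc(y_1,\ldots,[x,y_l],\ldots,y_i)$$
again takes values in $U(\n)$. Considering the highest power of $x$ in
(\ref{E2}), we see that $x$ acts injectively on $H^i(\n,U)$. Thus
$H^{i-1}(\n,U)$ maps onto $H^i(\g,U)$, and the lemma follows from (\ref{E2}).
\end{proof}

\begin{proposition}
Let $A$ be a noetherian, connected, residually nilpotent Hopf algebra of
finite injective dimension $d$. Then $\dim_kP(A)\leq d$.
\end{proposition}

\begin{proof}
Put $\g=P(A)$ and $K=U(\g)\subseteq A$. The module $M=A\otimes_Kk$ is non-zero
and finitely generated. By the double Ext spectral sequence
\cite[(3.2.2)]{BZ}, $\Ext^i_A(M,A)\neq0$ for some $i\leq d$. Since $A$ is free
over $K$ on both sides and $K$ is noetherian, the space
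$$\Ext^i_A(M,A)\;\cong\;\Ext^i_K(k,A)$$
is a direct sum of copies of $H^i(\g,U(\g))$. So $H^i(\g,U(\g))\neq0$.

The $m$th term of the lower central series of $\g$ lies in $(A^+)^m$. Hence no
non-zero subalgebra of $\g$ is perfect, and each has an ideal of codimension
one. If $\dim_k\g>i$, we obtain a chain
$$\g=\g^0\supset\g^1\supset\cdots\supset\g^{i+1},$$
each term an ideal of codimension one in its predecessor. All the $U(\g^l)$
are noetherian, by Lemma \ref{sec2.1}. Applying the lemma above $i$ times
gives $H^0(\g^i,U(\g^i))\neq0$, and one more application gives a
contradiction. Therefore $\dim_k\g\leq i\leq d$.
\end{proof}

\subsection{Proofs of Theorem \ref{sec0.3} and Corollary \ref{sec0.3}}
\label{sec5.4}
In the theorem, (a)$\Rightarrow$(b) is Proposition \ref{sec5.3},
(b)$\Rightarrow$(c) is Proposition \ref{sec5.2}, and (c)$\Rightarrow$(d) is
Proposition \ref{sec1.2}(b). The implication (d)$\Rightarrow$(a) holds by
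definition.

For the corollary, let $A$ be noetherian, connected and residually nilpotent.
Then $P(A)$ is a residually nilpotent Lie algebra whose enveloping algebra is
noetherian. If the Sierra-Walton conjecture holds for such Lie algebras, then
$A$ satisfies (b), and hence (d). Conversely, let $\g$ be a residually
nilpotent Lie algebra with $U(\g)$ noetherian. Then $U(\g)$ is a connected,
residually nilpotent Hopf algebra with $P(U(\g))=\g$. If Question \ref{sec0.1}
has a positive answer for $U(\g)$, then (a)$\Rightarrow$(b) shows that $\g$ is
finite dimensional. \qed

\section{Applications}
\label{sec6}

\subsection{Proof of Corollary \ref{sec0.4}}
\label{sec6.1}
By Theorem \ref{sec0.2}, $A$ is AS-Gorenstein of dimension $d$, and its
antipode is bijective. The trivial module has a resolution by finitely
generated graded free modules, so the left integral $\Ext^d_A(k,A)$ is a
graded right $A$-module. Being one-dimensional, it is annihilated by $A^+$.
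The left and right winding automorphisms which it determines are therefore the
identity. The statements about the dualising complex and the Nakayama
automorphism now follow from \cite[Proposition 4.5]{BZ}, that about $S^4$ from
\cite[Corollary 4.6]{BZ}, and the last one from \cite[Theorem 0.4]{BZ}. \qed

\subsection{Hopf structures on graded algebras}
\label{sec6.2}
In the next result no compatibility between the coproduct and the grading is
assumed. The reduction to the graded case follows \cite{BGZ}.

\begin{corollary}
Let $A$ be a noetherian Hopf algebra over a field of positive characteristic.
Suppose that, as an algebra, $A$ is connected graded and generated in degree
one. Then $A$ has finite GK-dimension, and is Auslander-Gorenstein,
Cohen-Macaulay and AS-Gorenstein.
\end{corollary}

\begin{proof}
Let $\pi:A\to k$ be the algebra map with kernel $A_{\geq1}$. The winding
automorphism $\tau(a)=\sum\pi(a_1)a_2$ satisfies $\epsilon\tau=\pi$, so it
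carries $A_{\geq1}$ onto $\ker\epsilon$. As $A$ is generated in degree one,
there are isomorphisms of graded algebras
$$A\;\cong\;\bigoplus_n(A_{\geq1})^n/(A_{\geq1})^{n+1}\;\cong\;
\bigoplus_n(\ker\epsilon)^n/(\ker\epsilon)^{n+1}.$$
The algebra on the right is a connected graded Hopf algebra. By Theorem
\ref{sec0.2} it has finite GK-dimension, and each of its graded prime factors
other than $k$ has a non-zero homogeneous central element of positive degree.
The same is then true of $A$, and Proposition \ref{sec1.2}(a) applies.
\end{proof}

\subsection{Signs and loop spaces}
\label{sec6.3}
We now adopt the convention of \cite{MM}, in which a sign $(-1)^{mn}$ appears
whenever elements of degrees $m$ and $n$ are interchanged. Commutators, and
the word ``central'', are understood in the graded sense.

\begin{theorem}
Let $A$ be a noetherian connected graded Hopf algebra in the sense of
\cite{MM}, over a field of characteristic $p>0$. Then $A$ is polycentral, and
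its Hilbert function is polynomially bounded.
\end{theorem}

\begin{proof}
For $p=2$ this is Theorem \ref{sec0.2}, so let $p$ be odd. Graded Hopf
subalgebras of $A$ are noetherian, since $A$ is free over them
\cite[Theorem 4.4]{MM}. Lemma \ref{sec2.2} holds with the same proof, as does
Lemma \ref{sec4.2} for elements $z$ of even degree. Homogeneous central
elements are normal, so Lemma \ref{sec1.3}(d) applies to them. As in
(\ref{sec4.3}), it is therefore enough to find a non-zero homogeneous central
primitive element when $A\neq k$.

Write $P(A)=P^{\rm ev}\oplus P^{\rm odd}$. The subalgebra generated by
$P^{\rm ev}$ is a noetherian graded Hopf algebra without signs. So, by
Proposition \ref{sec4.1}, $P^{\rm ev}$ is spanned by the elements $x_a^{p^i}$,
where $x_1,\ldots,x_m$ is a homogeneous basis of a Lie subalgebra $\g$. The
degrees occurring in $P^{\rm ev}$ lie in the set
$$T=\{p^i\deg x_a\mid 1\leq a\leq m,\ i\geq0\}.$$
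A non-zero integer $c$ is a difference of two elements of $T$ in only finitely
many ways. Indeed, if $c=p^i\deg x_a-p^j\deg x_b$, then $p^{\min(i,j)}$
divides $c$, and this bounds both $i$ and $j$.

We claim that $P^{\rm odd}$ is finite dimensional. If not, it occupies
infinitely many degrees. By Ramsey's theorem, there is an infinite set of
these degrees such that the sums of two distinct members lie either all in $T$
or all outside $T$. The first alternative contradicts the previous paragraph.
The second yields non-zero odd primitive elements $y_1,y_2,\ldots$, of
distinct degrees, with $y_iy_j+y_jy_i=0$ for $i\neq j$. Each $y_i^2$ is
primitive and commutes with all the $y_j$. So the restricted Lie algebra
generated by $y_1,\ldots,y_r$ has odd part $ky_1+\cdots+ky_r$. By
\cite[Theorem 6.11]{MM}, $y_{r+1}$ is not in the subalgebra generated by
$y_1,\ldots,y_r$. Thus all the $y_i$ together generate a graded Hopf
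subalgebra which is not affine, and hence not noetherian. This contradiction
proves the claim.

If every $x_a$ is nilpotent, then $P(A)$ is finite dimensional and Lemma
\ref{sec2.2}(b) applies. Otherwise, let $x=x_a$ be non-nilpotent. Then $\ad x$
is nilpotent on the finite dimensional graded space $\g\oplus P^{\rm odd}$, so
some $x^{p^i}$ commutes with $P(A)$. By Lemma \ref{sec4.2}, a higher $p$-power
of $x$ is the element required.
\end{proof}

\begin{corollary}
Let $X$ be a simply connected space. If the Pontryagin algebra
$H_*(\Omega X;\mathbb F_p)$ is noetherian, then the mod $p$ Betti numbers of
$\Omega X$ grow at most polynomially.
\end{corollary}

\subsection{Remarks}
\label{sec6.4}
(a) Proposition \ref{sec3.3}(a) is valid in every characteristic. A positively
graded counterexample to the Sierra-Walton conjecture in characteristic 0
would therefore have all symmetric powers of its adjoint module finitely
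generated. We do not know how to exclude such a Lie algebra. By Theorem
\ref{sec0.3}, its enveloping algebra would have infinite injective dimension,
and so would give a negative answer to Question \ref{sec0.1}.

(b) Residual nilpotence is essential to the proofs in (\ref{sec5.2}) and
(\ref{sec5.3}), but we know of no example showing that Theorem \ref{sec0.3}
needs it.

\begin{question}
Does every noetherian connected Hopf algebra with a finite dimensional space
of primitive elements have finite GK-dimension?
\end{question}

\end{document}
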